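\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\MM}{\mathfrak{M}_n^e(o)}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\Hom}{\mathrm{Hom}}
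\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\St}{\mathrm{std}}
\newcommand{\Ht}{\mathrm{ht}}

\begin{document}

\title{Frobenius classes of $\ell$-adic local systems and Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g$ over $\Fq$. H.~Yu proved that the number of Frobenius-fixed $\ell$-adic local systems of rank $n$ with given tame, regular semisimple and generic local monodromies is a number of Higgs bundles, up to a power of $q$. We refine this count by prescribing also the Frobenius conjugacy classes at finitely many points. We extend Yu's identity to an exact formula for products of squared Frobenius traces. For all but finitely many values of the genus and the number of punctures, we show that the Frobenius classes become equidistributed and independent in $PU(n)$ as $q\to\infty$, with a power saving. When $g\geq 3$, this holds in every rank and characteristic with no hypothesis on the local monodromies, which may be wild, non-semisimple, non-generic or absent. It fails in genus $2$.
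\end{abstract}
\maketitle

\section{Introduction}

On a curve over a finite field, only finitely many irreducible $\ell$-adic local systems of given rank and local monodromies are fixed by Frobenius. Drinfeld \cite{Dr} counted them in the unramified case of rank $2$, and Deligne \cite{De} conjectured the general shape of the answer. Further cases were treated by Arinkin (see \cite{De}), by Deligne and Flicker \cite{DF}, and by Yu \cite{Yu1,Yu2}. Abe and Yu \cite{AY} recently expressed the tame counts by a Lefschetz formula on a $p$-adic moduli space. Our starting point is Yu's theorem \cite{Yu} that, in the generic case, the count equals a count of Higgs bundles.

These results prescribe the action of the inertia groups. But each of the local systems counted also has a Frobenius class at every other point of the curve. This article counts the local systems with these classes prescribed as well.

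The closest earlier work on this question is that of Sawin and Templier \cite{ST}. For families with a monomial supercuspidal local condition, they show that the Hecke kernels are pure perverse sheaves. They deduce that traces of Hecke operators are sums of Weil numbers, and they obtain upper bounds of the order of the size of the family. Estimating the largest of these Weil numbers is among the questions listed in their introduction. Hecke operators in the counting problem were also considered by Kontsevich \cite{Ko}. In rank one, equidistribution as $q\to\infty$ is the subject of \cite{Ka2,FFK}. Over number fields one lets the level or the weight grow instead, see \cite{ShT}.

\subsection{Counting with Frobenius traces}\label{s11}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$, of characteristic $p\neq\ell$. Let $S$ be a finite set of closed points, and let $n\geq 2$. A bar denotes base change to $k=\overline{\mathbb F}_q$. Let $\RR=(\RR_x)_{x\in\overline S}$ be a Frobenius-invariant family of $\Ql$-local systems of rank $n$ on the punctured henselian discs. We write $E(\RR)$ for the set of classes of irreducible local systems on $\overline X-\overline S$ that have these local monodromies and are fixed by Frobenius. We identify $\Ql$ with $\mathbb C$.

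Each $\LL\in E(\RR)$ extends to $X-S$, uniquely up to a twist from the base field. By Lafforgue \cite{La}, we can choose the extension pure of weight $0$. Its Frobenius at a closed point $x\notin S$ thus gives a conjugacy class
\[\Theta_x(\LL)\subset PU(n)\]
that depends only on $\LL$. For a finite set $\Sigma$ of closed points outside $S$, put $\Theta(\LL)=(\Theta_x(\LL))_{x\in\Sigma}$ and $\bG=PGL_n^\Sigma$. The character of a representation $V$ of $\bG$ is denoted by $\chi_V$.

We say that $\RR$ is \emph{in general position} if $S\ne\emptyset$ and the following hold. Each $\RR_x$ is a sum of distinct tame characters $\varepsilon_{x,1},\dots,\varepsilon_{x,n}$. The product of all the $\varepsilon_{x,i}$ is trivial. For $0<m<n$, no product formed by taking $m$ of the characters at each $x\in\overline S$ is trivial. This is Deligne's criterion for genericity \cite[2.10]{De}.

Let $(e,n)=1$, and let $o=(o_v)_{v\in S}$ be a family of polynomials similar to $\RR$ \cite[Definition 1.1]{Yu}. This means that each $o_v$ has distinct roots, that Frobenius permutes them as it permutes the $\varepsilon_{x,i}$, and that the sum of all roots over $\overline S$ is zero. Let $\MM$ be the moduli space of stable logarithmic Higgs bundles $(\E,\varphi)$ of rank $n$ and degree $e$ whose residues have characteristic polynomials $o$. Put $d=2n^2(g-1)+2+(n^2-n)\deg S$. Yu's main theorem \cite[Theorem 1.2]{Yu} is
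\begin{equation}\label{yu}
|E(\RR)|=q^{-d/2}\,|\MM(\Fq)|.
\end{equation}

Our first result inserts Frobenius traces into this identity. We say that $o$ is in general position if, for $0<m<n$, no sum formed by taking $m$ of its roots at each $x\in\overline S$ is zero. For $x\notin S$, let $\nu_x(\E,\varphi)$ be the number of $\varphi$-stable hyperplanes in the fiber $\E_x$ that are rational over the residue field $\kappa_x$. When the spectral curve is smooth, this is its number of $\kappa_x$-points above $x$.

\begin{theorem}\label{A}
Suppose that $\RR$ and $o$ are in general position, and that $h^0(X,\ooo_X(\sum_{x\in\Sigma}x))=1$. Then
\[\sum_{\LL\in E(\RR)}\ \prod_{x\in\Sigma}|\Tr\,\Theta_x(\LL)|^2=q^{-d/2}\sum_{(\E,\varphi)\in\MM(\Fq)}\ \prod_{x\in\Sigma}\nu_x(\E,\varphi).\]
\end{theorem}

The condition on $\Sigma$ holds whenever $\deg\Sigma$ is less than the gonality of $X$. For $\Sigma=\emptyset$ the formula is \eqref{yu}.

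\subsection{Counting with prescribed Frobenius classes}

The main results allow any set $\Sigma$ and any character of $\bG$. They use the following condition on a pair of integers $(g,s)$:
\begin{equation}\tag{H}
g\geq1\ \text{ and }\ 2g+s\geq6,\qquad\text{or}\qquad g=0,\ s\geq9\ \text{ and }\ (p,n)\neq(2,2).
\end{equation}

\begin{theorem}\label{B}
Suppose that $\RR$ is in general position, that $o$ is similar to $\RR$, and that $(g,\deg S)$ satisfies {\rm(H)}. For every $\Sigma$ and every representation $V$ of $\bG$,
\[\sum_{\LL\in E(\RR)}\chi_V(\Theta(\LL))=\dim V^{\bG}\cdot q^{-d/2}|\MM(\Fq)|+O(q^{(d-1)/2}).\]
The implied constant depends only on $g$, $n$, $\deg S$, $\deg\Sigma$ and $V$.
\end{theorem}

The number \eqref{yu} is asymptotic to $q^{d/2}$, so Weyl's criterion applies. Let $\Omega_x\subseteq PU(n)$ be conjugation-invariant sets whose boundaries have Haar measure zero. As $q\to\infty$, we get
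\[\big|\{\LL\in E(\RR):\Theta_x(\LL)\subseteq\Omega_x\ \text{for all } x\in\Sigma\}\big|=\Big(\prod_{x\in\Sigma}\mathrm{vol}(\Omega_x)+o(1)\Big)\,q^{-d/2}|\MM(\Fq)|.\]

Next we remove all the hypotheses on $\RR$. The set $S$ may be empty.

\begin{theorem}\label{C}
Suppose that $g\geq3$, and let $\RR$ be arbitrary. For every $\Sigma$, every representation $V$ of $\bG$ and every $\epsilon>0$,
\[\sum_{\LL\in E(\RR)}\chi_V(\Theta(\LL))=\big(\dim V^{\bG}+O(q^{-1/2+\epsilon})\big)\,|E(\RR)|.\]
The implied constant depends only on $g$, $n$, $\deg S$, the Swan conductors of $\RR$, $\deg\Sigma$, $V$ and $\epsilon$.

The same holds in any genus if $(g,s)$ satisfies {\rm(H)}, where $s$ is the number of rational points of $S$ at which $\RR_x$ is a sum of distinct tame characters, each fixed by Frobenius.
\end{theorem}

No point of $X$ is exceptional in these theorems, and the curve may vary with $q$.

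\begin{remark}
The bound $g\geq3$ cannot be lowered. Take $g=n=2$ and $S=\emptyset$, and let $\iota$ be the hyperelliptic involution. It fixes every irreducible $SL_2$-local system on $\overline X$, as one sees by lifting to characteristic zero and using \cite{Ru}. So the projective representations of $\pi_1(X)$ attached to $\LL$ and $\iota^*\LL$ agree on the geometric fundamental group. They differ by elements of its centralizer, which is trivial, of order $2$, or a Klein group. In the last case both images lie in $\mathfrak S_4$. Hence $\Theta_x(\LL)^{12}=\Theta_{\iota x}(\LL)^{12}$ for all $\LL$, and the two classes are not independent.

We do not determine which of the other cases excluded by (H) are true exceptions. Nor do we obtain an exact formula beyond the range of Theorem \ref{A}.
\end{remark}

\subsection{Ideas of the proofs}

Theorem \ref{A} follows Yu's comparison between the trace formula of $GL_n$ and that of its Lie algebra. His reduction to unipotent terms is not available once a Hecke operator is present. We compare the remaining terms by changing the eigenvalues of a meromorphic endomorphism.

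For the other two theorems, we must show that no sheaf supported over the diagonal of the moduli of bundles contributes to a non-trivial Hecke kernel (Theorem \ref{G}). Direct dimension estimates give this for a few small $V$. To pass to all $V$, we localize the category of kernels at the generic Higgs bundle. There, Hecke functors act on characteristic cycles by translations in the Jacobian of the spectral curve, and these translations are independent. We conclude with a version of Larsen's alternative \cite{Ka1} for non-commutative algebras. Finally, a tensor power argument treats all types at the ramified places at once, without geometrizing them.

Several of the tools have precedents. Quotients by negligible perverse sheaves go back to Gabber and Loeser \cite{GL}. Kr\"amer \cite{Kr} uses characteristic cycles to bound Tannakian groups from below. Exactness of Hecke functors on suitable quotient categories was proved by Gaitsgory \cite{Ga} and by F\ae rgeman and Raskin \cite{FR}.

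\section{Langlands correspondences and types}

This section collects the facts on automorphic forms that we use. Let $G=GL_n$ and $F=\Fq(X)$. Let $\AAA$ be the ring of ad\`eles and $a$ an id\`ele of degree $1$. We write $F_v,\ooo_v,\kappa_v,q_v$ for the usual local data.

\subsection{The spectrum}\label{spec}

For an effective divisor $D$ with principal congruence subgroup $K(D)$, put
\[\mathcal H=L^2(G(F)\backslash G(\AAA)/a^{\mathbb Z}K(D)).\]
Let $1_0$ be the projector onto the functions supported in degree $0$ modulo $n$. For $\Sigma$ disjoint from $D$, let $T_V$ be the spherical Hecke operator with Satake transform $\chi_V$.

By the spectral decomposition \cite{MW2}, the description of the residual spectrum \cite{MW1}, and \cite{La}, each point in the joint spectrum of the unramified Hecke operators on $\mathcal H$ is of one of two kinds.
\begin{enumerate}
\item[(a)] At every place $z\notin D$, two of its Satake parameters have ratio $q_z$.
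\item[(b)] Its Satake parameters are the Frobenius eigenvalues of a lisse Weil sheaf of rank $n$ on $X-D$. This sheaf is pure of weight $0$, and its Swan conductors are bounded in terms of $n$ and $\deg D$. We call these points \emph{tempered}.
\end{enumerate}

Let $\Pi$ be the spectral projector onto the tempered points whose sheaf is geometrically irreducible. Its image consists of cusp forms. In degree $0$ these are supported on a family of bundles that is bounded in terms of $g$, $n$ and $\deg D$ \cite{Ha}. Each geometric local system $\LL$ that occurs gives $n$ distinct representations, each with multiplicity one. They are the twists of one of them, say $\pi_\LL$, by the characters of the degree modulo $n$. Expand $1_0$ in these characters. Since the non-trivial ones permute the $n$ twists without fixed points, we get
\begin{equation}\label{trPi}
\Tr(1_0\,\Pi\,f)=\sum_\LL\Tr\,\pi_\LL(f)
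\end{equation}
for every $K(D)$-bi-invariant test function $f$ supported in degree $0$. The local components of $\pi_\LL$ are tempered, and the restrictions to inertia of their $\ell$-adic parameters are the local monodromies of $\LL$ \cite{La}.

\subsection{Types}\label{types}

An inertial type $\tau$ at $v$ is the restriction to inertia of a Weil--Deligne representation, together with its nilpotent operator. Write $\tau'\preceq\tau$ if the two have the same semisimple part and the nilpotent operator of $\tau'$ is a degeneration of that of $\tau$. Schneider and Zink \cite[\S6]{SZ} attach to $\tau$ a representation $\sigma(\tau)$ of $G(\ooo_v)$, whose level is bounded in terms of the Swan conductor. It has the following properties for $\pi$ irreducible and tempered.
\begin{enumerate}
\item If $\pi$ has type $\tau$, it contains $\sigma(\tau)$ once. If $\pi$ contains $\sigma(\tau)$, its type is $\preceq\tau$.
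\item The multiplicity of $\sigma(\tau)$ in $\pi$ is at most $n!$.
\item If $\tau'\prec\tau$, then $\dim\sigma(\tau')=O_n(q_v^{-1})\dim\sigma(\tau)$.
\end{enumerate}
The last two properties are read off from the construction. For (2), $\sigma(\tau)$ is a summand of the representation induced from a Bushnell--Kutzko type. The Hecke algebra of that type is a tensor product of affine Hecke algebras of type $A$, and its simple modules have dimension at most $n!$. For (3), $\sigma(\tau)$ is induced from $\kappa\otimes\sigma_{\mathcal P}$, where $\kappa$ and the inducing subgroup do not depend on the nilpotent operator. The $\sigma_{\mathcal P}$ run through one Harish-Chandra series of a product of finite general linear groups, indexed by tuples of partitions. Their dimensions are proportional to generic degrees of type $A$. These are polynomials whose degree increases strictly with the nilpotent orbit.

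Suppose that the monodromy at $v$ is tame and regular semisimple. Then we may use the Deligne--Lusztig representation $\rho_v=\pm R_{T_v}^G\theta_v$. It occurs once in the representations of that type and not at all in the others \cite[Proposition 2.3.2 and the proof of Theorem 2.4.4]{Yu}. If $T_v$ is split, the same is true of $\theta_v$ viewed as a character of the Iwahori subgroup, by Frobenius reciprocity. If $\RR$ is in general position, every automorphic representation containing $\rho=\bigotimes\rho_v$ is cuspidal and corresponds to an element of $E(\RR)$ \cite[Theorem 2.4.1 and Proposition 2.4.3]{Yu}.

\section{The trace formula with a Hecke operator}

In this section we prove Theorem \ref{A}. The later sections do not depend on it.

\subsection{Test functions}

Let $f$ be a test function on $\mathfrak{gl}_n(\AAA)$, or a test function on $G(\AAA)$ supported in degree $0$. The truncated trace of \cite{Yu} is
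\begin{equation}\label{J}
J(f)=\int_{G(F)\backslash G(\AAA)^e}\ \sum_{\gamma}f(y^{-1}\gamma y)\,dy .
\end{equation}
Here $\gamma$ runs over the rational elements for which the pair $(\E_y,\gamma)$ is semistable, that is, no $\gamma$-stable subbundle has slope greater than $e/n$. This form of the truncation is obtained in the proof of \cite[Theorem 5.1.5]{Yu}, by an argument that does not involve the test function.

For $x\in\Sigma$, put $\Lambda=\ooo_x^n$ and let $\Lambda'$ run over its sublattices of colength one. Define
\[f_x=q_x^{1-n}\sum_{\Lambda'}\mathbf 1_{\{\gamma\Lambda'\subseteq\Lambda,\ \det\gamma\in\ooo_x^\times\}},\qquad
\tilde f_x=q_x^{1-n}\sum_{\Lambda'}\mathbf 1_{\{\gamma\Lambda'\subseteq\Lambda,\ \Tr\gamma\in\ooo_x\}}.\]
The function $f_x$ is the product of the normalized first Hecke operator with its adjoint, so its Satake transform is $|\Tr|^2$. The lattice appearing in $\tilde f_x$ is $\End\Lambda+\End\Lambda'$, which is dual to $\End\Lambda\cap\End\Lambda'$. Hence $\tilde f_x$ is the Fourier transform of $\nu_x=\sum_{\Lambda'}\mathbf 1_{\End\Lambda\cap\End\Lambda'}$ for an additive character of conductor $\ooo_x$.

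For $v\in S$, let $f_v$ be the character of the dual of $\rho_v$, inflated to $G(\ooo_v)$. Choose $t_v\in\mathrm{Lie}(T_v)(\kappa_v)$ with characteristic polynomial $o_v$. Let $\tilde f_v$ be $q_v^{-(n^2-n)/2}$ times the finite Fourier transform of the orbit of $t_v$, inflated to $\mathfrak{gl}_n(\ooo_v)$. At the other places take the characteristic functions of the integral points. Call the two products $f$ and $\tilde f$.

The proof of \cite[Theorem 3.3.1]{Yu} applies to $f$, because the kernels attached to proper parabolic subgroups are still killed by $\rho$. It shows that $J(f)$ is the left side of Theorem \ref{A}. Now take the function $h$ of \cite[Theorem 5.1.5]{Yu} and weight its factor at each $x\in\Sigma$ by $\nu_x$. That theorem, the Poisson formula of \cite[\S3.4]{Yu} and the local Fourier transforms above give
\[\frac1{q-1}\sum_{\MM(\Fq)}\prod_{x\in\Sigma}\nu_x=J(h)=q^{(1-g)n^2}J(\hat h)=q^{d/2-1}J(\tilde f).\]
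It remains to prove
\begin{equation}\label{compare}
q\,J(f)=(q-1)\,J(\tilde f).
\end{equation}

Suppose that $(\E,\gamma)$ contributes to either side. Every exterior power of $\gamma$ has at most simple poles, all lying in $\Sigma$. By the hypothesis on $\Sigma$, the characteristic polynomial of $\gamma$ has coefficients in $\Fq$. In particular $f_x(\gamma)=\tilde f_x(\gamma)$ when $\gamma$ is invertible. Write $\gamma=s+u$ for the additive Jordan decomposition. Then $A=\Fq[s]$ is a finite \'etale algebra and $\Fq[\gamma]=A[u]$.

\subsection{Changing the eigenvalues}

Fix an \'etale $\Fq$-algebra $A$. For a generator $s$ of $A$, let $\mathcal X(s)$ be the groupoid of the following data: a bundle $\E$ of degree $e$, an embedding of $A$ in the generic endomorphisms of $\E$, and a nilpotent generic endomorphism $u$ commuting with $A$. We require that $\gamma=s+u$ be regular outside $\Sigma$, that $(\E,\gamma)$ be semistable, and that $\tilde f_x(\gamma)\neq0$ for $x\in\Sigma$.

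\begin{lemm}\label{change}
For two generators $s,s'$ there is an equivalence $\mathcal X(s)\cong\mathcal X(s')$ that modifies $\E$ only at $\Sigma$, and that preserves $A$, $u$ and the values of the $\tilde f_x$.
\end{lemm}

\begin{proof}
Let $\Lambda$ be the lattice of $\E$ at $x\in\Sigma$. If it is stable under $A[u]$, we keep it. Otherwise $\Lambda'=\Lambda\cap\gamma^{-1}\Lambda$ is forced, and $\tilde f_x(\gamma)=q_x^{1-n}$.

In this second case, put $\Lambda_0=\Lambda$. Define $\Lambda_{i+1}=\Lambda_i+\gamma\Lambda_i$ for $i\geq0$, and $\Lambda_{i-1}=\Lambda_i\cap\gamma^{-1}\Lambda_i$ for $i\leq0$. The chain stabilizes at two $A[u]$-stable lattices $\Lambda^-\subset\Lambda^+$. The map $\gamma:\Lambda_i/\Lambda_{i-1}\to\Lambda_{i+1}/\Lambda_i$ is surjective for $i\geq0$ and injective for $i\leq0$. So every non-zero step has length one, and $\gamma$ maps it isomorphically onto the next non-zero step. Let $w$ span the lowest step. Then $M=\Lambda^+/\Lambda^-$ is a $\kappa_x$-vector space with basis $w,\gamma w,\dots,\gamma^{m-1}w$, and
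\[\Lambda/\Lambda^-=\langle w,\gamma w,\dots,\gamma^{j-1}w\rangle,\qquad 0<j<m.\]
Conversely, take stable lattices $\Lambda^-\subset\Lambda^+$ whose quotient is a cyclic $\kappa_x\otimes A[u]$-module of dimension $m$, a generating line $\kappa_xw$, and $0<j<m$. This formula then defines a lattice that gives back the same data. The data depend on $A[u]$ only. So we can replace $\gamma$ by $s'+u$ in the formula, and this defines the equivalence.

It remains to check semistability. A stable subspace of the generic fiber cuts out a submodule $M_1\subseteq M$. By division of polynomials, $M_1\cap(\Lambda/\Lambda^-)$ has dimension $\max(0,j+\dim M_1-m)$, whichever generator is used. So the stable subbundles keep their degrees.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Let $v\in S$, and let $G_A$ be the centralizer of $A$ in the automorphism group of the fiber $\E_v$. It is the centralizer of any generator $s$. The Deligne--Lusztig character formula \cite[Theorem 4.2]{DL} reads
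\[f_v(s+u)=\frac{\pm1}{|G_A(\kappa_v)|}\sum_{y\,:\,y^{-1}Ay\subseteq\mathrm{Lie}(T_v)}Q^{G_A}_{yT_vy^{-1}}(1+u)\,\theta_v^{-1}(y^{-1}sy),\]
where $Q$ is a Green function. We have used that $1+s^{-1}u$ and $1+u$ are conjugate in $G_A$. The Kazhdan--Springer formula (see \cite{Le} and \cite[Appendix A]{KV}) gives the same expression for $\tilde f_v(s+u)$, with $\theta_v^{-1}$ replaced by the additive character $\psi_0(\Tr_{\kappa_v/\Fq}\Tr(t_v\,\cdot))$. Here $\psi_0$ is a fixed non-trivial character of $\Fq$.

By Lemma \ref{change}, $J(f)$ and $J(\tilde f)$ are therefore linear combinations, with the same coefficients, of the sums
\[\sum_{s\in A^\times,\ \Fq[s]=A}\theta(s)\qquad\text{and}\qquad\sum_{s\in A,\ \Fq[s]=A}\psi(s)\]
respectively. Here $\theta$ and $\psi$ are the products over $v\in S$ of the pull-backs of the local characters along embeddings $A\to\mathrm{Lie}(T_v)(\kappa_v)$. M\"obius inversion expresses both sums in the same way through complete sums over the subalgebras $A'\subseteq A$.

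Suppose that $A'\neq\Fq$. A homomorphism $A'\to k$ has an eigenbundle of some rank $0<m<n$. It thus selects $m$ of the characters $\varepsilon_{x,i}$, and $m$ of the roots of $o$, at each $x\in\overline S$. Pull $\theta$ and $\psi$ back by the norm and the trace from a field that splits everything. On the factor indexed by our homomorphism, they are given by the product of the selected characters (up to inversion) and by the sum of the selected roots. Both are non-trivial by general position, so both complete sums vanish. For $A'=\Fq$ both characters are trivial, and the sums are $q-1$ and $q$. This proves \eqref{compare}. \qed

\section{Generic bundles and generic Higgs bundles}

In this section and the next we work over $k$. Fix a set $S_0$ of $s$ points such that (H) holds. Put
\[c=2g-2+s\geq4,\qquad\delta(r)=r^2(g-1)+1+\tfrac12sr(r-1),\qquad\delta=\delta(n).\]
Let $\B^e$ be the stack of bundles of rank $n$ and degree $e$ with full flags at $S_0$; now $e$ is any integer. This stack is smooth and irreducible of dimension $\delta-1$. We write $\cEnd(\E)$ for the sheaf of endomorphisms that preserve the flags.

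\subsection{Bundles with endomorphisms}

The following is the ``very good'' property of Beilinson and Drinfeld \cite{BD}.

\begin{lemm}\label{good}
The stack of pairs $(\E,\gamma)$, with $\E\in\B^e$ and $\gamma$ a non-scalar endomorphism, has dimension less than $\delta$.
\end{lemm}

\begin{proof}
First let $\gamma$ be nilpotent. Fix the ranks $r_i$ of the bundles $\ker\gamma^i/\ker\gamma^{i-1}$, and the position of this filtration relative to the flags. Let $\mathfrak p\supseteq\mathfrak n$ be the subsheaves of $\cEnd(\E)$ that preserve, respectively lower, the filtration. Deformations of the filtered pair are governed by the complex $[\gamma,\cdot]:\mathfrak p\to\mathfrak n$. This map is generically surjective, since the centralizer of $\gamma$ has dimension $\sum r_i^2$. So the complex has no $\mathbb H^2$, and the stratum has dimension at most $-\chi(\mathfrak p/\mathfrak n)=\sum(\delta(r_i)-1)$.

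In general, decompose $\E$ by the eigenvalues of $\gamma$. We obtain $m\geq2$ ranks $r_i$ in all, and there are at most $m$ eigenvalues. The dimension is at most
\[m+\sum(\delta(r_i)-1)=\delta+(m-1)-c\sum_{i<j}r_ir_j<\delta.\qedhere\]
\end{proof}

Thus, if $\B^e_h$ is the locus where $\dim\End(\E)=h$, we have
\begin{equation}\label{Bh}
\dim\B^e_h+h\leq\delta-1\qquad(h\geq2).
\end{equation}

\subsection{Independence of Hecke translations}

A point of $T^*\B^e$ is a Higgs field $\varphi$ whose poles are simple, lie in $S_0$, and have residues that lower the flags. The fiber over a point of $\B^e_h$ has dimension $\delta-1+h$. By \eqref{Bh}, $T^*\B^e$ has dimension $2\delta-1$, and only one component has this dimension. A Higgs bundle over an algebraically closed extension of $k$ is called \emph{generic} if it lies over the generic point of that component. Its underlying bundle is then generic in $\B^e$.

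The Hitchin base is $\mathcal A=\bigoplus_{i=1}^nH^0(\omega^i((i-1)S_0))$, and spectral curves lie in the total space of $\omega(S_0)$. For $i\geq2$, the $i$-th line bundle has degree at least $2g+2$.

For any $y\notin S_0$, there is a point $a^0=(0,\dots,0,a_n)\in\mathcal A$ such that $a_n$ vanishes at least twice at $y$ and has a simple zero somewhere, as a section of $\omega(S_0)^n$. If $s>0$, take the simple zero in $S_0$; if $s=0$, take it at a general point. The spectral curve of $a^0$ is integral by Eisenstein's criterion. So the general spectral curve is integral, and it is smooth above $S_0$.

Both $\dim\mathcal A$ and the arithmetic genus of a spectral curve equal $\delta$. Line bundles on general spectral curves therefore form a family of Higgs bundles of dimension $2\delta-1$ \cite{BNR}. Hence a generic Higgs bundle is a line bundle on the generic spectral curve $C$.

Evaluation at $y$ maps $\mathcal A$ onto the space of monic polynomials of degree $n$ if $g\geq1$, and onto those of trace zero if $g=0$. By (H), the curve $C$ has $n$ distinct points above every $y\in X(k)-S_0$. Let $\Sigma$ be a finite set of such points, and number the points of $C$ above them. For $\mu\in(\mathbb Z^n)^\Sigma$, write $\mu\cdot(\E,\varphi)$ for the twist by the corresponding divisor of $C$. Over the locus where $\varphi$ has distinct eigenvalues on $\Sigma$, these twists are given by correspondences that are finite \'etale on both sides. So they preserve genericity.

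\begin{prop}\label{indep}
Let $(\E,\varphi)$ be generic, and let $\mu\neq0$ lie in the root lattice of $GL_n^\Sigma$. Then $\mu\cdot(\E,\varphi)\not\cong(\E,\varphi)$.
\end{prop}

\begin{proof}
Choose $y\in\Sigma$ with $\mu_y\neq0$. Let $\mathcal A'$ be the space of $a\in\mathcal A$ together with an ordering $w_1,\dots,w_n$ of the roots at $y$. It is an affine space of dimension $\delta$, and $a^0$ defines a point of it. In a local coordinate $t$ at $y$, the universal spectral curve $\mathcal C$ over $\mathcal A'$ has an equation
\[\prod_i(w-w_i)=t\,Q(t,w,a).\]
We work near the point $c_0=(t=0,w=0,a^0)$, at which $Q$ vanishes. The divisor of $t$ is the sum of the distinct prime divisors $D_i=\{t=0,w=w_i\}$. The hypersurface $\mathcal C$ is smooth at their generic points. It is also smooth where $t\neq0$, as one sees by varying $a_n$. So it is normal near $c_0$.

An isomorphism as in the statement gives a function on $C$ with divisor $\mu$. We may assume that it is defined over a finite extension of $k(\mathcal A')$. Its norm is a function on $\mathcal C$. Near $c_0$, the divisor of this norm is $N\sum_i\mu_{y,i}D_i$ with $N>0$, plus components that do not dominate $\mathcal A'$. The fibers near $a^0$ are integral, so those components are pulled back from $\mathcal A'$ and are principal. Subtracting a multiple of the divisor of $t$, we obtain a non-zero effective Cartier divisor $\sum m_iD_i$ near $c_0$, with $m_j=0$ for some $j$.

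Consider the subvariety $D'=\{w=w_j,Q=0\}$ of $\mathcal C$. It passes through $c_0$ and has dimension at least $\delta$ there. By Krull's theorem, it meets our Cartier divisor in dimension at least $\delta-1$. But for $i\neq j$, the intersection $D'\cap D_i$ is the subset of $\mathcal A'$ where $w_i=w_j$ and $Q(0,w_j,a)=0$. These two conditions are independent, because we can add to $a_n$ a section with a simple zero at $y$. So the intersection has dimension $\delta-2$, a contradiction.
\end{proof}

\subsection{Small meromorphic automorphisms}

Let $x\notin S_0$, and let $\mu=(\mu_1\geq\dots\geq\mu_n)$ have sum zero. Put $\Ht(\mu)=\frac12\sum_{i<j}(\mu_i-\mu_j)$. This is half the dimension of the orbit of type $\mu$ in the affine Grassmannian. Let $Z^\mu_\E$ be the variety of flag-preserving automorphisms of $\E|_{X-x}$ that have relative position $\mu$ at $x$, taken modulo scalars.

\begin{prop}\label{small}
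For general $\E\in\B^0$ and $0\neq\mu\leq(2,0,\dots,0,-2)$, we have $\dim Z^\mu_\E<\Ht(\mu)$.
\end{prop}

\begin{proof}
Suppose first that $g\geq1$. Take $\E_0=\bigoplus L_i$, with $L_i$ general of degree $0$. Use the standard flag at $\lfloor s/2\rfloor$ points and the opposite flag at the others. For $i\neq j$, the $(i,j)$ entry $M_{ij}$ of $\cEnd(\E_0)$ is a general line bundle of degree at most $-\lfloor s/2\rfloor\leq g-3$. Hence
\[H^0(M_{ij}(2x))=0,\qquad H^1(M_{ij}(x))\neq0.\]

Deform $\E_0$ in a direction $\xi$ whose entries $\xi_{ij}$ are non-zero in $H^1(M_{ij}(x))$. A section of $\cEnd(\E_0)(x)$ is a constant diagonal matrix $(f_i)$. The obstruction to extending it has entries $\pm(f_i-f_j)\xi_{ij}$, so only scalars extend. Thus $H^0(\cEnd(\E)(x))=k$ for general $\E$. In particular $Z^\mu_\E=\emptyset$ for $\mu=(1,0,\dots,0,-1)$.

The other values of $\mu$ have $\Ht(\mu)$ equal to $2n-2$, to $2n-3$ with $n\geq3$, or to $2n-4$ with $n\geq4$. So it is enough to show that $\dim Z^\mu_\E\leq n-1$. Consider the closed cone of those $\gamma\in H^0(\cEnd(\E)(2x))$ whose determinant is constant and all of whose exterior powers have a pole of order at most $2$. Its dimension is upper semicontinuous in $\E$. At $\E_0$ we have $\gamma=\mathrm{diag}(f_i)$, and a non-constant $f_i$ has a double pole. So at most one entry is non-constant, and in that case another entry is zero. Since $h^0(\ooo(2x))\leq2$, the cone has dimension at most $n$, as required.

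If $g=0$, take $\E_0=\ooo^n$. Use the standard flag at three points, the opposite flag at three others, and a flag whose line is spanned by $(1,\dots,1)$ at three more. A section of $\ooo(2x)$ with three zeros vanishes. So all sections of $\cEnd(\E_0)(2x)$ are scalar matrices. The same holds for general $\E$, and all the $Z_\E^\mu$ in question are empty.
\end{proof}

\section{Hecke kernels at the generic Higgs bundle}

This section proves the geometric statement behind Theorems \ref{B} and \ref{C}.

\subsection{Kernels}\label{kernels}

Let $D\geq S_0$ be a non-zero effective divisor. Let $G_D$ be the group of invertible matrices over $\ooo_D$ that are upper triangular at $S_0$, and put $\Gamma=G_D/\mathbb G_m$. Let $\tB=\coprod_e\tB^e$ be the stack of bundles trivialized along $D$. It is a $G_D$-torsor over $\B=\coprod_e\B^e$, and a $\Gamma$-torsor over the rigidification of $\B$ by scalars. In the moduli space of simple objects of $\B^e$, choose a non-empty affine open subscheme $N^e$. Its preimage $Y^e\subseteq\tB^e$ is a smooth variety and a $\Gamma$-torsor over $N^e$. Put $Y=\coprod Y^e$.

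A \emph{kernel} is a constructible $\Ql$-complex on $\tB\times\tB$. Let $\Sigma$ be a finite subset of $(X-D)(k)$. By the geometric Satake equivalence \cite{MV}, representations $V$ of $GL_n^\Sigma$ act on kernels by composition with Hecke functors on either side. We write $VK$ and $KV$ for the two actions. We write $\St_x$ for the standard representation at $x$, so that $\St_x\otimes\St_x^*=1\oplus\Ad_x$. Let $\bT$ be the diagonal torus of $\bG$.

All complexes on $\Gamma$ are assumed to come from mixed complexes over a finite field. For such a complex $\sF$, let $\Delta_!(\sF)$ be the $!$-image of $\Ql[\dim\tB]\boxtimes\sF$ under
\[\tB\times\Gamma\to\tB\times\tB,\qquad(b,\gamma)\mapsto(b,b\gamma).\]
Let $\Delta(\sF)$ be its restriction to $Y\times Y$. There the map is a closed immersion, whose image we call $R$. Up to a shift, $\Delta_!(\sF)$ is the kernel of convolution with $\sF$. Convolution commutes with Hecke functors, so we have isomorphisms
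\begin{equation}\label{central}
V\Delta_!(\sF)\cong\Delta_!(\sF)V.
\end{equation}
They are natural in $\sF$ and $V$, and compatible with tensor products and with moving the points of $\Sigma$.

By a constituent of a complex, we mean a simple subquotient of one of its perverse cohomology sheaves.

\begin{theorem}\label{G}
Let $\sP,\sP'$ be simple perverse sheaves on $\Gamma$, and let $V$ be a non-trivial irreducible representation of $\bG$. Let $K$ be a kernel on $\tB^0\times\tB^0$ that restricts to $\Delta(\sP)$ on $Y^0\times Y^0$. Then $\Delta(\sP')$ is not a constituent of $(VK)|_{Y^0\times Y^0}$.
\end{theorem}

\subsection{Localization}

We use the singular support $SS$ and the characteristic cycle $CC$ of Beilinson \cite{Be} and Saito \cite{Sa}; see \cite{UYZ,Ba} for $\Ql$-coefficients. The facts we need are the following.
\begin{itemize}
\item Both commute with smooth pull-back, so they make sense on smooth stacks.
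\item The singular support of a complex is the union of those of its constituents.
\item For $f$ proper, $SS(f_*K)$ is contained in the direct image $f_\circ SS(K)$.
\item For $K$ perverse, $CC(K)$ is effective and its support is $SS(K)$.
\item (Milnor formula.) If $dh$ meets $SS(K)$ at an isolated point, the local intersection number of $dh$ with $CC(K)$ is the total dimension of the vanishing cycles $R\Phi_h(K)[-1]$ there.
\end{itemize}

A covector of $\tB$ is a Higgs field with poles bounded by $D$. A covector of $\tB\times\tB$ is called generic if both of its components are pulled back from generic points of $T^*\B$. A kernel is \emph{negligible} if its singular support contains no generic covector. In particular, kernels that vanish on $Y\times Y$ are negligible.

Let $\mathcal D$ be the Verdier quotient by the negligible kernels. It inherits the perverse $t$-structure, and its heart $\mathcal Q$ is the corresponding Serre quotient \cite[\S3.6]{GL}. For a perverse kernel $K$ and a generic covector $b$, let $m(K,b)$ be the Hilbert--Samuel multiplicity of the cycle $CC(K)$ at $b$. This number is additive in $K$, and it is positive exactly when $b\in SS(K)$. Let $\mu b$ be the covector obtained by twisting the first component of $b$ by $\mu$. We normalize the action of $V$ so that no sign appears in the next formula.

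\begin{lemm}\label{exact}
Both Hecke actions descend to $\mathcal D$ and are $t$-exact there. For $K\in\mathcal Q$,
\[m(VK,b)=\sum_\mu\dim V_\mu\cdot m(K,\mu b).\]
\end{lemm}

\begin{proof}
The minuscule representations generate the representation ring, and every irreducible representation is a summand of a tensor product of them. So we may take $V$ minuscule, at a point $x$. Its Hecke functor is given by the stack of pairs $\E'\subseteq\E$ with $\E/\E'\cong k_x^r$. Both projections of this stack are Grassmann bundles.

Higgs fields on $\E$ and $\E'$ have the same pull-back to this stack exactly when they agree away from $x$. Let $\Omega$ be the locus of Higgs fields with distinct eigenvalues at $x$. Over $\Omega$, the scheme of such pairs of Higgs fields is finite \'etale over both sides. Its fibers are indexed by the weights of $V$.

Pass to a smooth chart $Z'$ of the target. Let $f:Z\to Z'$ be the resulting Grassmann bundle, and $K'$ the perverse pull-back of a perverse kernel $K$ to $Z$. Put $C'=f_\circ SS(K')$. By the previous paragraph, $C'\cap\Omega$ has pure dimension $\dim Z'$. Take a closed point $\xi\in C'\cap\Omega$ above $z\in Z'$.

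There is a function $h$ near $z$ with $dh(z)=\xi$, such that $dh$ meets $C'$ only above $z$. To see this, embed a neighborhood of $z$ in an affine space with $z$ at the origin. Add to a linear form with differential $\xi$ a general polynomial whose terms have degree $2$ or $3$. The differential of such a polynomial at any other point is arbitrary, so a dimension count applies.

Now $h\circ f$ has finitely many characteristic points above $z$. So $R\Phi_{h\circ f}(K')[-1]$ is a perverse sheaf with finite support there. By proper base change, $R\Phi_h(f_*K')[-1]$ is concentrated in degree $0$ at $z$. Vanishing cycles are $t$-exact, so the Milnor formula gives $\xi\notin SS(\pH^if_*K')$ for $i\neq0$.

Finally, take $\xi$ on a single component of $C'$, and compare the Milnor formulas on $Z$ and $Z'$. By the projection formula, $CC(f_*K')$ is over $\Omega$ the transform of $CC(K)$ by our finite \'etale correspondence. This correspondence preserves genericity, and the lemma follows.
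\end{proof}

Write $\I^e(\sF)$ for the object of $\mathcal D$ defined by $\Delta(\sF)$ on $Y^e\times Y^e$, and omit $e$ when it is $0$. All extensions of $\Delta(\sF)$ to $\tB^e\times\tB^e$ give the same object. Shrinking $N^e$ does not change it either.

For $\sP$ perverse, the generic covectors in $SS(\Delta(\sP))$ are those that lie above its support and have the form $((\E,\varphi),(\E,-\varphi))$. Indeed, a covector pulled back from $N^e\times N^e$ restricts on $R=Y\times\Gamma$ to the sum of its two components, and this sum must vanish. We call such covectors \emph{diagonal}. In particular $\I^e(\sP)\neq0$ if $\sP\ne0$.

\begin{coro}\label{cor}
Let $\sP$ be a perverse sheaf on $\Gamma$ and $V$ a representation of $\bG$.
\begin{enumerate}
\item If $\sP$ is simple, then $\I^e(\sP)$ is simple and all its Hecke transforms are semisimple.
\item We have $\dim\Hom_{\mathcal Q}(V\I(\sP),\I(\sP))\leq C\dim V^{\bT}$, with $C$ independent of $V$.
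\item Let $y\notin\Sigma\cup D$. If $\Ad_y\I^e(\sP')$ is simple, it is not a constituent of $V\I^e(\sP)$.
\end{enumerate}
\end{coro}

\begin{proof}
For (1), represent $\I^e(\sP)$ by the intermediate extension. It is pure, and Hecke functors preserve purity. For (2), let $b$ be a diagonal covector. Proposition \ref{indep} and Lemma \ref{exact} give $m(V\I(\sP),b)=\dim V^{\bT}\cdot m(\I(\sP),b)$. This bounds the multiplicity in $V\I(\sP)$ of each constituent of $\I(\sP)$. For (3), the singular support of $\Ad_y\I^e(\sP')$ contains the twist of a diagonal covector by a root at $y$. By Proposition \ref{indep}, that of $V\I^e(\sP)$ contains no such covector.
\end{proof}

\subsection{Small representations}

\begin{lemm}\label{four}
Let $\sP$ and $\sP'$ be simple.
\begin{enumerate}
\item For all $e$ and all $y\notin D$, the objects $\St_y\I^e(\sP)$ and $\Ad_y\I^e(\sP)$ are simple.
\item Let $V$ be a non-trivial irreducible summand of $\Ad_x\otimes\Ad_{x'}$, where $x=x'$ is allowed. Then $\I(\sP')$ is not a constituent of $V\I(\sP)$.
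\end{enumerate}
\end{lemm}

\begin{proof}
We begin with (2) for $x=x'$. Shrink $N^0$ so that Proposition \ref{small} holds at all its points. Let $K$ be the extension by zero of $\Delta(\sP)$, and $\mathcal J$ its intermediate extension. If (2) fails, then by purity $\Delta(\sP')$ is a direct summand of $V\mathcal J$ on $Y^0\times Y^0$. The composite $VK\to V\mathcal J\to\Delta(\sP')$ is non-zero in $\mathcal D$. So there is a non-zero morphism $(VK)|_R\to\Delta(\sP')$.

Over a point of $Y^0$ with underlying bundle $\E$, the complex $(VK)|_R$ is computed by integrating translates of $\sP$ over $\coprod_\mu Z_\E^\mu$, against the Satake sheaf of $V$. On $Z^\mu_\E$ that sheaf lies in degrees at most $-2\Ht(\mu)$. At the point $Z^0_\E$ it lies in negative degrees. Since $2\dim Z^\mu_\E-2\Ht(\mu)<0$ for $\mu\neq0$, we get $(VK)|_R\in\pD^{<0}$. This is a contradiction.

It follows by adjunction that $\dim\End((1\oplus\Ad_y)\I^e(\sP))=2$ for $e=0$. This dimension does not depend on $e$. Indeed, by \eqref{central} and adjunction,
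\[\End(\St_y\St_y^*\,\I^{e+1})=\End(\St_y\,\I^e\,\St_y^*)=\Hom(\I^e,(1\oplus\Ad_y)^{\otimes2}\I^e).\]
So $\Ad_y\I^e(\sP)$ is simple and is not isomorphic to $\I^e(\sP)$. Then $\End(\St_y\I^e(\sP))$ has dimension one, which proves (1). The case $x\neq x'$ of (2) now follows by adjunction from Corollary \ref{cor}(3).
\end{proof}

\subsection{Moving a point}

Let $\sP$ be perverse, and write $\I^e=\I^e(\sP)$. Let $V$ and $W$ be representations of $\bG$. A morphism $\beta:V\I\to\I$ gives two morphisms $VW\I\to W\I$. The first, $W\beta$, uses the symmetry $V\otimes W\cong W\otimes V$. The second, $\beta W$, uses \eqref{central}.

\begin{lemm}\label{move}
We have $W\beta=\beta W$.
\end{lemm}

\begin{proof}
Choose $y\notin\Sigma\cup D$, and identify $\St_y\I^e$ with $\I^{e+1}\St_y$. By Corollary \ref{cor}(3) and Lemma \ref{four}(1), we have $\Hom(V\I^e,\Ad_y\I^e)=0$ for all $e$. By adjunction, the maps
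\[\Hom(V\I^e,\I^e)\longrightarrow\Hom(V\St_y\I^e,\St_y\I^e)\longleftarrow\Hom(V\I^{e+1},\I^{e+1})\]
given by the left and the right action of $\St_y$ are therefore bijective. So there is a family $(\beta^e)_{e\in\mathbb Z}$ with $\beta^0=\beta$ and
\begin{equation}\label{std}
\St_y\,\beta^e=\beta^{e+1}\,\St_y.
\end{equation}
We claim that \eqref{std} then holds at every point of $X-D$, including those of $\Sigma$.

Consider the complexes on $\tB\times\tB\times(X-D)$ that are locally acyclic over $X-D$. Vanishing cycles are $t$-exact, so this class is stable under taking constituents. Restriction to a fiber, shifted by $[-1]$, is $t$-exact on it. Form the quotient by the complexes all of whose closed fibers are negligible. Let $\mathbf H$ be the Hecke functor of $\St$ at the moving point. It takes values in our class, and it is $t$-exact into the quotient. The two sides of \eqref{std} are the fibers at $y$ of two morphisms $V\mathbf H\I^e\to\mathbf H\I^e$. At a point of $\Sigma$, the isomorphism $V\mathbf H\cong\mathbf HV$ restricts to the symmetry of the Satake category, by the construction of that symmetry through fusion.

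We show that $\mathbf H\I^e(\sP')$ is simple in the quotient when $\sP'$ is simple. Let $K_1$ be a subobject, with quotient $K_2$, and apply the Hecke functor $\mathbf H^*$ of $\St^*$ at the moving point. The simple perverse sheaf $\Delta(\sP')\boxtimes\Ql[1]$ is a summand of $\mathbf H^*\mathbf H\I^e(\sP')$. So it is a constituent of $\mathbf H^*K_i$ for some $i$. Then no fiber of $K_i$ is negligible. The fibers of $\mathbf H\I^e(\sP')$ are simple by Lemma \ref{four}(1), so all fibers of the other piece are negligible.

Thus every non-zero subobject of $\mathbf H\I^e$ has a non-zero fiber at $y$. Apply this to the image of the difference of our two morphisms. The difference must vanish, and the claim follows.

By iteration and naturality, $U\beta^e=\beta^{e+r}U$ for every summand $U$ of a tensor product of $r$ representations $\st_{}{}\!\!$ $\St_x$ with $x\in\Sigma$. For a suitable product $\mathbf d$ of powers of determinants, this applies both to $U=\mathbf d$ and to $U=W\otimes\mathbf d$. Since $\mathbf d$ acts invertibly, the lemma follows.
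\end{proof}

\subsection{Proof of Theorem \ref{G}}

Suppose that the theorem fails. Then $\I(\sP')$ is a summand of $V\I(\sP)$. It is a proper summand, because $V$ has a non-zero weight and so $V\I(\sP)$ has non-diagonal generic covectors. Hence $\dim\End(V\I(\sP))\geq2$. By adjunction, $\I(\sP)$ is a summand of $W\I(\sP)$ for some non-trivial irreducible $W\subseteq V^*\otimes V$. We will construct from this an algebra that contradicts Proposition \ref{larsen}.

Let $\mathcal J$ be the intermediate extension of $\Delta(\sP)$. Only the restrictions to $Y^0\times Y^0$ of finitely many Hecke transforms enter the construction. We may therefore work over a large quasi-compact $\Gamma$-stable open substack, where the decomposition theorem holds \cite{Su}. It gives a split surjection $\beta:W\mathcal J\to\mathcal J$. Let $\beta':W^*\mathcal J\to\mathcal J$ be adjoint to a section of $\beta$. Then
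\begin{equation}\label{unit}
\beta\circ W\beta'\circ\mathrm{coev}=\mathrm{id}.
\end{equation}

Fix $m>\dim\bG$. Let $\sP^\dagger$ be the pull-back by inversion of the Verdier dual of $\sP$. Put $\sF=(\sP*\sP^\dagger)^{*m}$, where $*$ is convolution with compact supports. Up to a scalar, the trace function of $\sF$ is the $m$-th power of the product of that of $\sP$ with its adjoint. So $\sF\neq0$. Single out the $i$-th factor $\sP$ of $\sF$, and convolve $\beta$ and $\beta'$ with the factors to its left and right. We obtain morphisms in $\mathcal D$,
\[\beta_i:W\I(\sF)\to\I(\sF),\qquad\beta_i':W^*\I(\sF)\to\I(\sF)\qquad(1\leq i\leq m),\]
which still satisfy \eqref{unit}.

Let $i<j$. Let $b_1:U_1\I(\sF)\to\I(\sF)$ be $\beta_i$ or $\beta_i'$, and let $b_2:U_2\I(\sF)\to\I(\sF)$ be $\beta_j$ or $\beta_j'$. We claim that
\begin{equation}\label{inter}
b_1\circ U_1b_2=b_2\circ b_1U_2 .
\end{equation}
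Cut the convolution as $\sF=\sF_1*\sF_2$ between the two chosen factors. Let $K_l$ be the extension by zero of $\Delta(\sF_l)$, for $l=1,2$. For any kernel $K$, let $K^Y$ be the extension by zero of its restriction to $Y\times Y$. Using the map from the extension by zero to $\mathcal J$, we see that $b_l$ comes, by convolution with the other half of $\sF$, from an actual morphism of kernels $c_l:(U_lK_l)^Y\to K_l$. The composition $\star$ of kernels with compact supports is a bifunctor, so
\[(c_1\star1)\circ(1\star c_2)=(1\star c_2)\circ(c_1\star1).\]
Each identity here belongs to a kernel that acts by a composite of Hecke functors, convolutions along $\Gamma$, and cut-offs to $Y$. Convolutions commute with the other two operations. Cut-offs are isomorphic to the identity on $\mathcal D$. So in $\mathcal D$ this equality becomes \eqref{inter}.

Choose $r$ such that $\sP_0=\pH^r(\sF)$ is non-zero. Let $A$ be the algebra of internal endomorphisms of $\I(\sP_0)$ for the action of the representations of $\bG$. It is an algebra with a rational action of $\bG$, characterized by
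\[\Hom_\bG(U,A)=\Hom_{\mathcal Q}(U\I(\sP_0),\I(\sP_0)).\]
The product of $b_1$ and $b_2$ in $A$ is $b_1\circ U_1b_2$.

Apply $\pH^r$ to $\beta_i$ and $\beta_i'$, and let $A_i\subseteq A$ be the subalgebra generated by the resulting images of $W$ and $W^*$. By \eqref{inter} and Lemma \ref{move}, the $A_i$ commute pairwise. By \eqref{unit}, the ideal of $A_i$ generated by the image of $W$ contains $1$. Corollary \ref{cor}(2) and Lemma \ref{four}(2) give the other two hypotheses of Proposition \ref{larsen}. That proposition says that $A=0$, whereas $\I(\sP_0)\neq0$. \qed

\section{End of the proofs of the main results}

We return to $\Fq$. We apply Theorem \ref{G} to the set $\overline\Sigma$ of geometric points above $\Sigma$. If $V=\boxtimes_{x\in\Sigma}V_x$ is irreducible, then $T_V$ is given by the trace function of the Satake sheaf $IC_V$, of weight $0$, that has the factor $V_x$ at every point above $x$.

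\subsection{Weights and $L^2$-norms}\label{norms}

Let $M$ be a class in the Grothendieck group of mixed perverse sheaves on a variety over $\Fq$. Let $t_{M,r}$ be its trace function over $\mathbb F_{q^r}$. We use the following form of quasi-orthogonality \cite[\S1.7]{Ka1}, as $r\to\infty$.
\begin{enumerate}
\item[(W1)] If $M\neq0$ has highest weight $w$, then $q^{-rw}\|t_{M,r}\|_2^2$ is bounded and does not tend to $0$.
\item[(W2)] Suppose that $M$ and $M'$ have weights at most $w$ and $w'$. Suppose also that their parts of weights $w$ and $w'$ have no common geometric constituent. Then $\langle t_{M,r},t_{M',r}\rangle=O(q^{r(w+w'-1)/2})$.
\end{enumerate}
Both follow from Deligne's bounds on weights. Indeed, for perverse sheaves $P$ and $P'$, the group $H^i_c(P\otimes\mathbb DP')$ vanishes for $i>0$ and is dual to $\Hom(P,P')$ for $i=0$.

\subsection{Proof of Theorem \ref{C}}

We may assume that $q$ is large, that $V$ is irreducible and that $E(\RR)\neq\emptyset$. Let $S_0$ be the set of $s$ points in the statement; it may be taken empty if $g\geq3$. Choose $D\neq0$ disjoint from $\Sigma$, containing $S$, and divisible by the levels of the types of \S\ref{types}. Choose a rational point $z\notin D\cup\Sigma$. Write $N=N^0$ and $Y=Y^0$, taken over $\Fq$, and put $\eta=q^{-1/2+\epsilon}$.

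The data $(X,S_0,D,\Sigma,z)$ with bounded numerical invariants are parametrized by a scheme of finite type over $\mathbb Z$. After stratifying it, we can choose $N$ in families. All implied constants below are then uniform.

Let $1_Y$ be the projector of $\mathcal H$ onto the functions supported on $Y(\Fq)$. For an irreducible representation $\sigma$ of $\Gamma(\Fq)$, let $e_\sigma$ be the isotypic projector. Put
\[M_\sigma=\Tr(1_Ye_\sigma)=(\dim\sigma)^2|N(\Fq)|,\qquad\omega_\sigma(T)=\Tr(1_Ye_\sigma T)/M_\sigma.\]
The functional $\omega_\sigma$ is a probability measure on the Hecke spectrum. Define
\[\Xi=\sum_i(-q)^{-i}\,T_{\wedge^i\Ad_z}.\]
Its eigenvalue is $\det(1-q^{-1}\Ad)$, evaluated at the Satake parameter at $z$. By \S\ref{spec}, it vanishes at the non-tempered points and equals $1+O(q^{-1})$ at the tempered ones.

\begin{prop}\label{state}
Uniformly in $\sigma$, we have $\omega_\sigma(\Xi T_V)=\dim V^\bG+O(\eta)$.
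\end{prop}

\begin{proof}
Put $T=\Xi T_V-\dim V^\bG$, and define it in the same way over every $\mathbb F_{q^r}$. Its operator norm is bounded independently of $r$. Consider the class function
\[\kappa_r(\gamma)=q^{-r\dim Y}\sum_{y\in Y(\mathbb F_{q^r})}T(y,y\gamma)\]
on $\Gamma(\mathbb F_{q^r})$. It is the trace function of a class $\kappa$ in the Grothendieck group. We claim that convolution with $\kappa$ lowers weights by at least one.

Let $M$ be a class on $\Gamma$ with weights at most $w$. Apply $T$ to the extension by zero of $\Delta(M)$, and restrict the result to $Y\times Y$. Since $T$ is bounded, (W1) shows that this class has weights at most $w+\dim Y$. By Theorem \ref{G}, its constituents of the form $\Delta(\sP')$ come only from invariant vectors in $V\otimes\wedge^i\Ad_z$ with $i>0$. They therefore have smaller weight. Suppose that $M'=\kappa*M$ is non-zero, with highest weight $w'$. By (W2),
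\[\|t_{M',r}\|_2^2=q^{-r\dim Y}\langle T\,t_{\Delta(M),r},\,t_{\Delta(M'),r}\rangle=O(q^{r(w+w'-1)/2}).\]
Now (W1) gives $w'\leq w-1$, as claimed.

Starting from the point mass at the identity, we get $\|\kappa_r^{*m}\|_2^2=O(q^{-rm})$ as $r\to\infty$, for each $m$. By the Grothendieck--Lefschetz formula, this quantity is a signed sum of $r$-th powers of Frobenius eigenvalues. The number of terms is bounded over our parameter scheme, by constructibility. After cancellation, every remaining eigenvalue has absolute value at most $q^{-m}$. Hence $\|\kappa_1^{*m}\|_2^2\leq C_mq^{-m}$, with $C_m$ uniform.

Let $\hat\kappa(\sigma)$ be the scalar by which $\kappa_1$ acts on $\sigma$. Plancherel's formula gives
\[|\hat\kappa(\sigma)|^{2m}\leq C_m\,|\Gamma(\Fq)|\,q^{-m}.\]
Taking $m$ large, we get $\hat\kappa(\sigma)=O(\eta)$ for all $\sigma$. Finally, $\hat\kappa(\sigma)=q^{-\dim Y}|Y(\Fq)|\,\omega_\sigma(T)$, and $q^{-\dim Y}|Y(\Fq)|$ tends to $1$.
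\end{proof}

Taking $V$ trivial, we see that the non-tempered points have mass $O(\eta)$.

\begin{lemm}\label{irr}
We have $\omega_\sigma(\Pi)=1-O(\eta)$.
\end{lemm}

\begin{proof}
For $1\leq m\leq n^2$, let $\tau_m$ be the average of $T_{\Ad_y}$ over the places $y\notin D\cup\{z\}$ of degree $m$. Proposition \ref{state}, applied to pairs of distinct places, gives $\omega_\sigma(\Xi\tau_m^2)=O(\eta)$.

At a tempered point, let $u$ be the Frobenius acting on the geometric endomorphisms of trace zero of the corresponding sheaf. Its eigenvalues have modulus one. Deligne's theorem gives $\tau_m=\Tr(u^m)+O(q^{-1/2})$ at that point. If the sheaf is geometrically reducible, then $u$ acts on a non-zero space of dimension less than $n^2$. By Newton's identities and compactness, $\sum_m|\Tr(u^m)|^2$ is then bounded below by a positive constant depending only on $n$. So these points have mass $O(\eta)$.
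\end{proof}

Next we show that cusp forms have little mass outside $Y$. In degree $0$ they are supported over a quasi-compact open substack of $\B^0$. The number of isomorphism classes of its $\Fq$-points outside $N$ is the mass of the corresponding part of the inertia stack. By Lemma \ref{good}, this number is $O(q^{\delta-1})$. The level structures on one bundle form a transitive $\Gamma(\Fq)$-set, so they contribute at most $(\dim\sigma)^2$ to the rank of $e_\sigma$. Hence
\[\Tr(1_0\Pi e_\sigma)\leq(1+O(q^{-1}))M_\sigma .\]
By Lemma \ref{irr}, the positive functional $T\mapsto\Tr((1_0-1_Y)\Pi e_\sigma T)$ thus has mass $O(\eta M_\sigma)$. Let $m_\sigma(\LL)$ be the multiplicity of $\sigma$ in $\pi_\LL^{K(D)}$. Combining this with \eqref{trPi}, Proposition \ref{state} and Lemma \ref{irr}, we obtain
\begin{equation}\label{sigma}
\sum_\LL m_\sigma(\LL)\,\chi_V(\Theta(\LL))=\big(\dim V^\bG+O(\eta)\big)\dim\sigma\cdot|N(\Fq)|.
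\end{equation}
By additivity, \eqref{sigma} also holds for reducible $\sigma$.

Let $\tau=(\tau_v)$ be the family of types given by $\RR$. Let $\sigma$ be the tensor product of the Iwahori characters at $S_0$ and of the $\sigma(\tau_v)$ at the other places. It is trivial on $\Fq^\times$, because $E(\RR)\neq\emptyset$. Each element of $E(\RR)$ is counted once in \eqref{sigma}. Every other $\LL$ that appears has bounded multiplicity, and has one of boundedly many types $\tau'\prec\tau$. Apply \eqref{sigma} to $\tau'$ with $V$ trivial, and use \S\ref{types}(3). The number of these other $\LL$ is then $O(q^{-1}\dim\sigma\cdot|N(\Fq)|)$. So \eqref{sigma} remains true with the sum restricted to $E(\RR)$. Comparing with the case of trivial $V$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{B}}

By \eqref{yu}, we may assume that $V$ is irreducible and non-trivial. The points of $S$ and the tori $T_v$ need not be split. We therefore prove a vanishing statement over $k$, which does not depend on the $\Fq$-structure.

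Take $S_0=D=\overline S$, so that $d=2\delta$, and work in degree $0$. The characters $\varepsilon_{x,i}$ define a multiplicative local system $\mathscr L$ of rank one on $\Gamma$. Put $K^{\pm}=\Delta_!(\mathscr L^{\pm1}[\dim\Gamma])$.

Over $\B^0_h$, the map defining $\Delta_!$ has fibers of dimension $h-1$. By \eqref{Bh}, $\B^0_h$ has codimension greater than $h-1$ when $h\geq2$. So $K^\pm\in\pD^{\leq0}$, and the restriction of $K^\pm$ to the complement of $Y\times Y$ lies in $\pD^{<0}$.

We claim that $VK^+\in\pD^{\leq0}$. Let $P$ be a constituent of $K^+$, pure of weight $w$ over a finite field that splits all the data. It is equivariant under $\Gamma$ in each variable, against $\mathscr L$ or its inverse. Its stalks therefore vanish over decomposable parabolic bundles. Indeed, by general position, $\mathscr L$ is non-trivial on the group $\mathbb G_m$ that scales a proper summand. Indecomposable parabolic bundles of degree $0$ form a bounded family. So we can apply \S\ref{norms} to $P$ and $VP$, after passing to a $GL_m$-torsor that is a variety.

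By \S\ref{types}, the trace function of $P$ is cuspidal in each variable. Hence $\|t_{VP,r}\|_2\leq\dim V\cdot\|t_{P,r}\|_2$, where $V$ is viewed as a representation of $PGL_n^{\overline\Sigma}$. The complex $VP$ is pure of weight $w$, so $\pH^i(VP)$ has weight $w+i$. By (W1) it vanishes for $i>0$. This proves the claim.

The group $H_c^i(\tB^0\times\tB^0,VK^+\otimes K^-)$ is dual to $\Hom(VK^+,\mathbb DK^-[-i])$. It vanishes for $i>0$. Every non-zero subobject of $\pH^0(\mathbb DK^-)$ restricts on $Y\times Y$ to $\Delta(\mathscr L[\dim\Gamma])$. By Theorem \ref{G}, the group therefore vanishes for $i=0$ as well.

Let $\mathcal F$ be the stack of pairs $(\E,\gamma)$, where $\E\in\B^0$ and $\gamma$ is an automorphism outside $\Sigma$ whose poles are bounded by $V$. We restrict the underlying vector bundle to a quasi-compact open set that contains the bounded families met above. By base change, the group just considered is the cohomology of a $G_D\times\Gamma$-torsor over $\mathcal F/\mathbb G_m$. The coefficients are $IC_V\otimes\mathscr L^{\pm1}(\gamma)$, shifted by $2(\dim\tB+\dim\Gamma)$. Both signs are covered, since we can replace $\mathscr L$ by its inverse. A smooth fibration with connected fibers shifts the top degree of $H_c^*$ by twice its relative dimension. We conclude that
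\begin{equation}\label{vanish}
H^i_c(\mathcal F,IC_V\otimes\mathscr L^{\pm1}(\gamma))=0\qquad(i\geq d).
\end{equation}

Now forget the flags. This maps $\mathcal F$ to a stack $\mathcal F_0$ defined over $\Fq$, by a base change of Grothendieck--Springer maps. The direct image of $\mathscr L^{\pm1}$ is pulled back from a character sheaf on $G^{\overline S}$. For the appropriate sign, that sheaf has an $\Fq$-structure of weight $0$ whose trace function is $\pm$ the character of the dual of $\rho$ \cite{Lu,Sh}.

Let $e_\rho$ be this character, viewed as a test function. By \S\ref{types} and \eqref{trPi}, the operator $1_0e_\rho T_V$ has cuspidal image, and its trace is $\sum_{\LL\in E(\RR)}\chi_V(\Theta(\LL))$. We can also compute the trace by summing the kernel along the diagonal. This gives, up to sign, the weighted sum over $\mathcal F_0(\Fq)$ of the trace function of the tensor product of $IC_V$ with the character sheaf. By the Grothendieck--Lefschetz formula, Deligne's bounds and \eqref{vanish}, this sum is $O(q^{(d-1)/2})$.

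The implied constant is controlled by a sum of Betti numbers on a $GL_m$-torsor over $\mathcal F$. These are bounded uniformly by \cite{SFFK}, since Kummer sheaves have bounded complexity. This proves the theorem. For trivial $V$, the same argument leaves one line in degree $d$, and so gives $|E(\RR)|=q^{d/2}+O(q^{(d-1)/2})$ uniformly. \qed

\appendix

\section{Larsen's alternative for algebras}

Let $\bG=PGL_n^\Sigma$ over $\mathbb C$. Algebras are associative and unital, and $\bG$ acts on them rationally. We use standard facts on rings with polynomial identities from \cite[Chapter 13]{MR}.

\begin{prop}\label{larsen}
Let $A$ be a $\bG$-algebra with the following properties.
\begin{enumerate}
\item There is a constant $C$ such that $\dim\Hom_\bG(U,A)\leq C\dim U^{\bT}$ for all $U$.
\item No non-trivial irreducible summand of any $\Ad_x\otimes\Ad_{x'}$ occurs in $A$.
\item There are $m>\dim\bG$ pairwise commuting, finitely generated, $\bG$-stable subalgebras $A_i\subseteq A$. In each $A_i$, the non-trivial isotypic components generate the unit ideal.
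\end{enumerate}
Then $A=0$.
\end{prop}

\begin{proof}
Suppose that $A\neq0$. We may assume that the $A_i$ generate $A$. Words of length at most $r$ in the generators lie in isotypic components of highest weight $O(r)$. By (1), they span a space of dimension $O(r^{\dim\bG})$.

Let $B$ be a simple quotient ring of $A$, and $B_i$ the image of $A_i$. The center of $B$ is $\mathbb C$, since $B$ has countable dimension. We claim that $B=\bigotimes_iB_i$. The argument is the classical one of Martindale. Let $B'$ be generated by $B_2,\dots,B_m$, and take a shortest non-zero tensor $\sum_ja_j\otimes b_j$ in the kernel of $B_1\otimes B'\to B$. For $y\in B_1$, the tensor $\sum_j(a_1ya_j-a_jya_1)\otimes b_j$ lies in the kernel and is shorter. So $a_1ya_j=a_jya_1$ for all $y\in B_1$, and hence for all $y\in B$. As $B\otimes B^{\mathrm{op}}$ is simple, $a_j$ is proportional to $a_1$. The tensor thus has length one. But then $a_1Bb_1=0$, which is impossible in a simple ring. So $B=B_1\otimes B'$. It follows that $B'$ is simple, and the claim follows by induction.

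A finitely generated algebra of infinite dimension has at least linear growth. Since $m>\dim\bG$, some $B_i$ has finite dimension. The coaction gives an equivariant homomorphism $A_i\to\ooo(\bG)\otimes B_i$, whose image satisfies a polynomial identity. Let $R$ be the quotient of this image by a maximal proper $\bG$-stable ideal. It inherits (1) and (2).

Being finitely generated with a polynomial identity, $R$ has a quotient $M_r(\mathbb C)$. Take $r$ minimal. The coaction embeds $R$ in $M_r(\ooo(\bG))$. By the Artin--Procesi theorem, $R$ is an Azumaya algebra over its center $Z$. The algebra $Z$ is finitely generated and has no non-trivial $\bG$-stable ideal. So $Z=\ooo(\bG/H)$, where $H$ is reductive by Matsushima's criterion.

By (2), the $\Ad_x$ are irreducible and pairwise non-isomorphic as representations of $H$. By (1), each projection $H_x\subseteq PGL_n$ of $H$ is infinite. Indeed, take $U=(1\oplus\Ad_x)^{\otimes j}$. If $H_x$ were finite, we would have $\dim U^H\geq\dim U/|H_x|$, whereas $\dim U^{\bT}/\dim U\to0$ as $j\to\infty$. So $\mathrm{Lie}(H)$ is an $H$-submodule of $\bigoplus_x\Ad_x$ that projects non-trivially to every summand. Hence $H=\bG$, and $R=M_r(\mathbb C)$.

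If $\bG$ acted non-trivially on $M_r(\mathbb C)$, then some $\Ad_x$ would occur in it. This is excluded by (2), since $\Ad_x\subseteq\Ad_x\otimes\Ad_x$. So $\bG$ acts trivially on the non-zero quotient $R$ of $A_i$, contradicting (3).
\end{proof}

\end{document}
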